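# Overconvergence of $F$-isocrystals can be tested on curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Kedlaya's cut-by-curves conjecture: a convergent $F$-isocrystal on a smooth variety over a perfect field is overconvergent if its restriction to every curve is overconvergent. The same holds for overconvergence in any partial compactification. No uniformity over the curves is assumed.

## 1. Introduction

Let $k$ be a perfect field of characteristic $p>0$, let $X$ be a smooth $k$-variety, and let $X\subset Y$ be a dense open immersion of varieties. The category $F\text{-Isoc}(X,Y)$ of $F$-isocrystals overconvergent along $Y\setminus X$ is a full subcategory of the category $F\text{-Isoc}(X)$ of convergent ones. We call its objects *overconvergent in $Y$*. For proper $Y$ it is the category $F\text{-Isoc}^\dagger(X)$ of coefficients for rigid cohomology.

Deciding which convergent objects are overconvergent is a basic problem. Kramer-Miller [KM] extended two criteria from curves to higher dimension, namely small logarithmic decay in rank one and slope gaps greater than one. He deduced the Drinfeld–Kedlaya theorem from them. Kedlaya conjectured that the problem always reduces to curves [K1, Conjecture 5.17]. We prove this conjecture.

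Call $M\in F\text{-Isoc}(X)$ *overconvergent on curves* if its pullback is overconvergent in $\bar C$ for every morphism $\bar C\to Y$ from a smooth connected curve whose image meets $X$. Curves need not be geometrically connected.

**Theorem 1.1.** *A convergent $F$-isocrystal on $X$ is overconvergent in $Y$ if and only if it is overconvergent on curves. In particular, it lies in $F\text{-Isoc}^\dagger(X)$ if and only if its restriction to every smooth locally closed curve $C\subset X$ lies in $F\text{-Isoc}^\dagger(C)$.*

A nonconstant $\bar C\to Y$ factors through a curve in $Y$, so this is the conjecture as Kedlaya states it. The "only if" direction is functoriality. The second assertion follows from the first and (F2) below.

**Previous results.** The unit-root case follows from theorems of Crew and Tsuzuki; see [K1, §3]. For general slopes, the best results we know of are the following.

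* Shiho [S1] proved a criterion over uncountable fields, with no Frobenius structure required. He assumes that the vector bundle and connection already extend to a strict neighbourhood.
* Grubb, Kedlaya and Upton [GKU] treated finite $k$ and proper $Y$, using the theory of companions. They assume that after pullback along a single dominant morphism, the restrictions to all curves are tame.

Theorem 1.1 needs none of these hypotheses. With semistable reduction, it shows that the uniform tameness assumed in [GKU] is automatic. For uncountable $k$ it combines with [S2] to give the criterion anticipated in [K1, Remark 5.18]: a convergent $F$-isocrystal on a dense open subset of $X$ extends to $X$ if it extends on every curve.

**Idea of the proof.** The difficulty is uniformity. For $k=\mathbb F_p$, the function $\sum_j p^j(y^{p^{j!}}-y)t^{-j^2}$ is a Laurent polynomial at every Teichmüller value of $y$, yet it is not overconvergent. Moreover, the overconvergent bases on different curves are unrelated.

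We work with a function that does not depend on those bases. Over the perfection of $X$, the part of highest slope splits off. We evaluate suitable generators of it at several nearby points, transport them to one point, and take determinants. This gives a series $\Delta$ on a neighbourhood of the diagonal (§4).

On a curve, overconvergence forces the exponents of $\Delta$ into a cone. A convexity argument shows that one cone works for a dense set of curves (§6). Vanishing of coefficients passes from a dense set to the whole family, and Lagrange interpolation (§5) carries the result back to $X$. This proves overconvergence of the subobject generated by the highest slope. Extensions are handled in §7.

## 2. Known results and a reduction

We use the following facts. Here $U\subset X$ is a dense open subset.

**(F1)** The functors $F\text{-Isoc}(X,Y)\to F\text{-Isoc}(X)\to F\text{-Isoc}(U)$ are fully faithful [K1, Theorem 5.3]. Hence kernels and cokernels of morphisms between overconvergent objects are overconvergent. So are direct summands, fibre products and pushouts.

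**(F2)** If $M\in F\text{-Isoc}(X)$ and $M|_U$ is overconvergent in $Y$, then so is $M$ ([K3, Proposition 5.3.7] together with (F1)).

**(F3)** The category $F\text{-Isoc}(X,Y)$ is Zariski local on $Y$. It is unchanged by proper modifications of $Y$ outside $X$. It admits pushforward along finite flat maps that are étale over $X$ [K1, §2].

**(F4)** For connected $X$, the Newton polygon is constant on a dense open subset, where there is a slope filtration with increasing slopes. Unit-root objects correspond to continuous $p$-adic representations of $\pi_1$. On a curve, a unit-root object overconvergent at a boundary point has finite inertia there [K1, §§3–4].

**(F5)** An object of $F\text{-Isoc}(X,Y)$ extends, after a generically étale alteration of $Y$, to a locally free convergent log $F$-isocrystal with nilpotent residues on a smooth variety with strict normal crossings boundary [K4, Theorem 2.4.4]. Morphisms and exact sequences extend to such log extensions [K3, Theorem 6.4.5 and Lemma 3.2.14].

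On a smooth affine variety with a Frobenius lift $\varphi$, a unit-root object has a lattice $N^\circ$ with $\varphi^*N^\circ=N^\circ$. An isoclinic object is a summand of a unit-root object tensored with a constant isoclinic one. For objects with constant Newton polygon, (F4) therefore gives:

**(F6)** If all slopes are positive, then $\|\varphi^j\|\to0$. If all slopes are negative, then $\|\varphi^{-j}\|\to0$ after extension of scalars to the Witt vectors of the perfection.

**Lemma 2.1.** *Overconvergence in $Y$ can be checked after a generically étale alteration $f:Y'\to Y$ with $Y'$ smooth.*

*Proof.* Choose $U$ over which $f$ is finite étale. By flattening [RG] and (F3), we may modify $Y$ and $Y'$ outside $U$ so that $f$ is finite flat. Now $M|_U$ is a summand of $f_*f^*(M|_U)$. Apply (F3), (F1) and (F2). ∎

The next reduction follows the method of [K2] and [KM].

**Lemma 2.2.** *It suffices to prove Theorem 1.1 for $X=\mathbb G_m\times\mathbb A^d\subset Y=\mathbb A^1\times\mathbb A^d$ and for objects with constant Newton polygon.*

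*Proof.* We may assume that $Y$ is irreducible. By (F2) we may shrink $X$ so that the Newton polygon is constant. By [dJ1] and Lemma 2.1, we may assume that $Y$ is smooth with strict normal crossings boundary.

By [K2, Theorem 2], locally on $Y$ there is a finite étale map to $\mathbb A^{d+1}$ sending the boundary into the coordinate hyperplanes. Shrink $X$ to the preimage of the torus, and compose with
$$(x_0,\dots,x_d)\mapsto (t,y),\qquad t=x_0\cdots x_d,\quad y_i=x_i+(x_i-x_0)^p .$$
This map is finite, because the leading forms have no common nontrivial zero. It is therefore flat. Its Jacobian is $x_1\cdots x_d$, so it is étale over $t\ne0$.

Let $g$ be the composite. If $M$ is overconvergent on curves, so is $g_*M$, by base change and (F3). The Newton polygon of $g_*M$ is constant. Finally, $M$ is a summand of $g^*g_*M$. ∎

From now on $(X,Y)$ is this pair. Let $\mathcal C$ be the category of convergent $F$-isocrystals on $X$ that have constant Newton polygon and are overconvergent on curves. By (F1) on curves, $\mathcal C$ is closed under sums, tensor products, duals, kernels and cokernels.

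## 3. The highest slope

### Rings

Put $K=W(k)[1/p]$, with $|p|=p^{-1}$. Write $x=(t,y_1,\dots,y_d)$ and
$$R=K\langle t^{\pm1},y\rangle\ \subset\ \tilde R=K\langle t^{\pm1/p^\infty},y^{1/p^\infty}\rangle=W\big(k[t^{\pm1},y]^{\rm perf}\big)[1/p].$$
Let $\varphi$ be the Witt vector Frobenius. For $f=\sum_a f_a(y)t^a\in\tilde R$ and $r\ge0$, put
$$|f|_r=\sup_a|f_a|\,p^{-ra}\in[0,\infty].$$
For matrices we take the maximum over the entries. These norms are submultiplicative, log-convex in $r$, and lower semicontinuous for the topology of $|\cdot|_0$. Also $|\varphi f|_r=|f|_{pr}$.

Let $R^\dagger\subset R$ and $\tilde R^\dagger\subset\tilde R$ consist of the elements with $|f|_r<\infty$ for some $r>0$. If such an $f$ has $|f|_0<1$, then $|f|_r<1$ for small $r$. Approximating inverses gives two consequences. A map of finite projective modules over $R^\dagger$ or $\tilde R^\dagger$ is invertible if it becomes so over the completion. Elements of $R^\dagger$ that generate the unit ideal of $R$ generate that of $R^\dagger$.

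Convergent and overconvergent $F$-isocrystals are finite projective modules over $R$ and $R^\dagger$ respectively, with an integrable connection and a horizontal Frobenius structure [K1, §2]. A finitely generated $R$-module with connection is projective, so $\nabla$-stable submodules are direct summands as modules.

For $J=(J_0,J')\in\mathbb N^{d+1}$, put $\nabla^{[J]}=t^{J_0}\nabla_t^{J_0}\nabla_y^{J'}/J!$. On a convergent isocrystal, the norms of these operators grow subexponentially in $|J|$.

Let $\pi,\pi'$ be contractive homomorphisms from $R$ to a Banach $K$-algebra. Suppose that $u=(\pi'(t)/\pi(t)-1,\ \pi'(y)-\pi(y))$ has norm less than $1$. Taylor's formula gives the *transport* isomorphism
$$\pi'^*M\xrightarrow{\ \sim\ }\pi^*M,\qquad \pi'^*v\mapsto\sum_J u^J\,\pi^*(\nabla^{[J]}v).\tag{1}$$
Transport is transitive. It commutes with Frobenius, tensor operations and pullback.

### The subobject $P(M)$

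Let $M\ne0$ have constant Newton polygon and highest slope $\lambda$. Let $P(M)$ be the smallest subobject such that $M/P(M)$ has all slopes less than $\lambda$. It is the analogue of the maximal PBQ submodule of Chiarellotto and Tsuzuki [CT, T]. Sections 3–6 prove the following.

**Theorem 3.1.** *If $0\ne M\in\mathcal C$, then $P(M)$ is overconvergent.*

Let $\mathcal F\neq0$ be constant and isoclinic of slope $-\lambda$. Then $P(M\otimes\mathcal F)=P(M)\otimes\mathcal F$. Indeed, the inclusion $\subset$ is clear. For the other inclusion, if $M\otimes\mathcal F\to Q$ is a quotient with negative slopes, then the adjoint map $M\to Q\otimes\mathcal F^\vee$ kills $P(M)$.

Since $P(M)$ is a summand of $P(M)\otimes\mathcal F\otimes\mathcal F^\vee$, **we assume through §6 that the highest slope is $0$.** Write $0\to M_{<0}\to M\to N\to0$ with $N$ unit-root of rank $g$. A tilde on a module denotes extension of scalars to $\tilde R$.

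A *frame* of $M$ is a row $w=(w_1,\dots,w_g)$ in $\tilde M$ that lifts a basis of $\tilde N$ and satisfies $\varphi(w)=w\mu$. Here we require that $|\mu|_0=|\mu^{-1}|_0=1$, and that for some $D\geq0$ the matrix $\mu$ involves only powers $t^a$ with $a\ge-D$. In particular, $\mu^{-1}$ has entries in $\tilde R^\dagger$.

The next lemma is a version of the overconvergence of étale $\varphi$-modules over perfect rings; compare [KL].

**Lemma 3.2.** *Frames exist.*

*Proof.* The reduction modulo $p$ of a lattice $N^\circ$ is free [Sw], so $N^\circ$ is free. Let $\mu$ be its Frobenius matrix. Suppose that the reductions $\bar\mu^{\pm1}$ have poles in $t$ of order at most $D_0$, and put $D=3D_0+1$.

Suppose inductively that $\mu=\mu'+p^iZ$ with $i\ge1$, where $\mu'$ and $Z$ are integral and $\mu'$ has poles of order at most $D$. Change basis by $1-p^i\varphi^{-1}(\mu^{-1}Z)$. Modulo $p$, this replaces $Z$ by $\varphi^{-1}(\bar\mu^{-1}Z)\bar\mu$. A pole bound $h$ for $Z$ modulo $p$ thus becomes $(h+D_0)/p+D_0$. After finitely many repetitions the bound is at most $D$, and we pass to $i+1$. In the limit we obtain a basis of $\tilde N$ whose Frobenius matrix $\mu$ has the required form.

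Lift this basis to a row $w^0$ in $\tilde M$, and put $\Theta(v)=\varphi^{-1}(v\mu)$. The entries of $\Theta w^0-w^0$ lie in $\tilde M_{<0}$. By (F6), the limit $w=\lim_j\Theta^jw^0$ exists, and it is a frame. ∎

It follows that $\tilde M=\tilde M_{<0}\oplus\bigoplus_i\tilde Rw_i$. So the powers of $\varphi^{-1}$, and those of $\Theta$, are uniformly bounded.

The monomials $x^\alpha$, for $\alpha\in I=(\mathbb Z[1/p]\cap[0,1))^{d+1}$, form an orthonormal basis of $\tilde R$ over $R$. Write
$$w_i=\sum_{\alpha\in I}w_{i,\alpha}x^\alpha,\qquad \Sigma=\{\nabla^{[J]}w_{i,\alpha}\}_{i,\alpha,J}\subset M .$$

**Lemma 3.3.** *The set $\Sigma$ generates $P(M)$ over $R$.*

*Proof.* The module $P=R\Sigma$ is the smallest $\nabla$-stable submodule such that the $w_i$ lie in $\tilde P$. Since $w=\varphi(w)\mu^{-1}$, we have $P\subset R\varphi(P)$. The ranks agree, so equality holds and $P$ is a subobject. It surjects onto $N$, so $M/P$ has negative slopes.

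In any quotient with negative slopes, the image of $w=\Theta^jw$ is zero by (F6). Hence $P=P(M)$. ∎

The next lemma is a form of de Jong's opposite slope filtration [dJ2, §5], which is also a key input in [T].

**Lemma 3.4.** *Let $d=0$, and suppose that $M$ comes from $M^\dagger$ over $R^\dagger$. Then every frame lies in $M^\dagger\otimes\tilde R^\dagger$. Moreover, $P(M)$ comes from a subobject $P^\dagger\subset M^\dagger$, and the frame lies in $P^\dagger\otimes\tilde R^\dagger$.*

*Proof.* Here $R^\dagger$ is a principal ideal domain. Choose a basis of $M^\dagger$, with Frobenius matrix $A$. Let $f$ be the coordinate matrix of $w$. In these coordinates $\Theta(h)=\varphi^{-1}(A^{-1}h\mu)$, and $\Theta f=f$. Fix $r>0$ with $|A^{-1}|_r<\infty$. By log-convexity,
$$|\Theta h|_r\le C|h|_{r/p}\le C\,|h|_0^{1-1/p}\,|h|_r^{1/p}.$$

Let $f'$ be any finite truncation of $f$. The norms $|\Theta^jf'|_0$ are bounded independently of $j$ and $f'$. The displayed inequality then bounds $\limsup_j|\Theta^jf'|_r$ independently of $f'$. Also $|f-\Theta^jf'|_0\le C'|f-f'|_0$. Thus $f$ is a $|\cdot|_0$-limit of a $|\cdot|_r$-bounded sequence, so $|f|_r<\infty$.

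It follows that $\Sigma\subset M^\dagger$. By Lemma 3.3, the saturated submodule $P^\dagger=P(M)\cap M^\dagger$ generates $P(M)$. It is stable under $\varphi$ and $\nabla$, and it is a direct summand as a module. The remaining assertions follow. ∎

## 4. The determinant series

### Functions near the diagonal

Fix $n\ge1$. For $1\le j\le n$, take a variable $\epsilon_j$ and a $d$-tuple of variables $\eta_j$. Write $\xi=(\epsilon,\eta)$ and $A_0=k[t^{\pm1},y,\xi]^{\rm perf}$. For a series $F=\sum F_{a,b,e}\,t^ay^b\xi^e$ with coefficients in $K$, put
$$|F|_{r,s}=\sup|F_{a,b,e}|\,p^{-ra-s|e|},$$
where $|e|$ is the sum of the entries of $e$. For $s>0$, let $B_s$ be the completion of $W(A_0)[1/p]$ for $|\cdot|_{0,s}$. The variables are identified with their Teichmüller lifts.

Let $\operatorname{ord}$ denote the least total degree in $\xi$. Then
$$\Big|\sum_i p^i[h_i]\Big|_{0,s}=\max_i\,p^{-i-s\operatorname{ord}h_i}.\tag{2}$$
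Indeed, $[h]$ is the limit of $p^j$-th powers of coefficientwise lifts of $h^{1/p^j}$. So all its monomials have order at least $\operatorname{ord}h$, which gives $\le$. For the reverse inequality, take the least $i$ attaining the maximum. Discard the earlier terms, which are strictly smaller, and reduce modulo $p^{i+1}$. The same proof works for the order in any subset of the variables of a perfect polynomial ring.

Put $\epsilon_0=0$ and $\eta_0=0$. For $0\le j\le n$, define
$$\pi_j:\tilde R\to B_s,\qquad t^ay^b\mapsto t^a[1+\epsilon_j]^a[y+\eta_j]^b .$$
These homomorphisms are contractive, commute with $\varphi$, and preserve the grading by powers of $t$. The map $\pi_0$ is the inclusion. The tuple
$$u_j=\big([1+\epsilon_j]-1,\ [y+\eta_j]-y\big)$$
has $t$-degree zero and is congruent to $(\epsilon_j,\eta_j)$ modulo $pW(A_0)$. Hence $|u_j|_{r,s}\le p^{-\min(s,1)}$.

Let $P$ be a convergent $F$-isocrystal of rank $n$. Let $\omega$ generate $\det P$, and let $w$ be a finite row in $\tilde P$. Define $\Sigma\subset P$ as before, and write $\det(v_1,\dots,v_n)=(v_1\wedge\dots\wedge v_n)/\omega$. Transport each $\pi_j^*w_i$ to $\pi_0^*P$, and define
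$$\pi_1^*w_{i_1}\wedge\dots\wedge\pi_n^*w_{i_n}=\Delta_{i_1\dots i_n}\,\pi_0^*\omega .$$
Let $\Delta$ be the row of all the series $\Delta_{i_1\dots i_n}$. They lie in $B_s$ for every $s>0$. By (1),
$$\Delta_{i_1\dots i_n}=\sum_{\alpha_j,\,J_j}\det\big(\nabla^{[J_1]}w_{i_1,\alpha_1},\dots,\nabla^{[J_n]}w_{i_n,\alpha_n}\big)\prod_{j=1}^n u_j^{J_j}\pi_j(x^{\alpha_j}).\tag{3}$$

**Lemma 4.1.** *We have $\Delta\ne0$ if and only if $\Sigma$ generates $P$. There is a constant $C_0=C_0(p,n,d)$ such that, for $0\le r\le1$,*
$$\big|\det\big(\nabla^{[J_1]}w_{i_1,\alpha_1},\dots,\nabla^{[J_n]}w_{i_n,\alpha_n}\big)\big|_r\le C_0\,p^{|J_1|+\dots+|J_n|}\,|\Delta|_{r,1}.$$

*Proof.* Let $\mathcal A\subset B_1$ be the closed $W(k)$-span of the elements $t^ay^b\xi^e p^{-|\lfloor e\rfloor|}$, where the floor is taken in each entry. It is a subring. The unit ball of $B_1$ lies between $\mathcal A$ and $p^{-n(d+1)}\mathcal A$.

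Multiplying these monomials shows that $\mathcal A/p$ is the polynomial ring over $A_0/(\xi)$ in the variables $\xi/p$. Since $u/p-\xi/p$ has entries in $W(A_0)$, we may use $u/p$ as polynomial variables instead.

The ring $A_0/(\xi)$ is the $(n+1)$-fold tensor power of $k[X]^{\rm perf}$ over $k[X]$. It is therefore free over $k[X]$ on the products $\prod_{j=0}^n\pi_j(x^{\alpha_j})$, with $\alpha_j\in I$. Hence the elements
$$x^m\,(u/p)^J\prod_{j=0}^n\pi_j(x^{\alpha_j}),\qquad m\in\mathbb Z\times\mathbb N^d,$$
reduce to a $k$-basis of $\mathcal A/p$. So they form a topological $W(k)$-basis of $\mathcal A$.

Thus the coefficients in (3) are determined by $\Delta$. One of them is nonzero exactly when the $\nabla$-stable submodule $R\Sigma$ has rank $n$. This proves the first assertion.

Each basis element is homogeneous in $t$, and its degree differs from that of $x^m$ by less than $n+1$. Applying the comparison between $\mathcal A$ and the unit ball to each homogeneous component of $\Delta$ gives the estimate. ∎

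For the rest of this section, let $w$ be a frame of $M$ and let $P=P(M)$. Assume that the determinant is constant:
$$\nabla\omega=0,\qquad\varphi(\omega)=p^\nu\omega\quad\text{for some }\nu\in\mathbb Z.\tag{4}$$

**Proposition 4.2.** *If $|\Delta|_{r,1}<\infty$ for some $r>0$, then $P$ is overconvergent.*

*Proof.* We may take $r\le1$. By Lemma 4.1, all determinants of elements of $\Sigma$ lie in $R^\dagger$. They generate the unit ideal of $R$, and hence that of $R^\dagger$. Cramer's rule then gives a finite identity
$$v=\sum_l\lambda_l(v)\,v_l\qquad(v\in P).$$
Here $v_l\in\Sigma$, and each $\lambda_l$ is an $R^\dagger$-multiple of $\det(\,\cdot\,,v_2',\dots,v_n')$ for some $v'_i\in\Sigma$.

The idempotent matrix $(\lambda_l(v_{l'}))$ has entries in $R^\dagger$. So $P^\dagger=R^\dagger\Sigma$ is finite projective, and $P^\dagger\otimes R=P$. It is stable under $\nabla$.

The bound in Lemma 4.1 is uniform in the $\alpha_j$. Hence $\lambda_l(w_i)=\sum_\alpha\lambda_l(w_{i,\alpha})x^\alpha$ lies in $\tilde R^\dagger$, and so $w$ lies in $P^\dagger\otimes\tilde R^\dagger$.

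Put $P'=R^\dagger\varphi(P^\dagger)\cong\varphi^*P^\dagger$. Then $w=\varphi(w)\mu^{-1}$ lies in $P'\otimes\tilde R^\dagger$, so every $w_{i,\alpha}$ lies in $P'$. As $P'$ is $\nabla$-stable, $P^\dagger\subset P'$. This inclusion becomes an isomorphism over $R$, so it is an equality. Thus $P^\dagger$ carries the Frobenius structure. ∎

Say that a series is *supported in the cone $\beta$* if all its monomials satisfy $a+\beta|e|\ge-nD$.

**Lemma 4.3.** *If $|\Delta|_{r,s}<\infty$ with $r,s>0$, then $\Delta$ is supported in the cone $s/r$.*

*Proof.* Transport commutes with Frobenius, so
$$\varphi(\Delta)=p^{-\nu}\,\Delta\cdot(\pi_1\mu\otimes\dots\otimes\pi_n\mu).$$
For all $r,s>0$ we have $|\pi_j\mu|_{r,s}\le p^{Dr}$. Hence $|\Delta|_{pr,ps}\le p^{\nu+nDr}|\Delta|_{r,s}$. Iterating,
$$\log_p|\Delta|_{p^jr,\,p^js}\le nDr\,p^j+O(j).$$
A monomial with nonzero coefficient therefore satisfies $-p^j(ra+s|e|)\le nDr\,p^j+O(j)$. Divide by $p^j$ and let $j\to\infty$. ∎

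## 5. Restriction to polynomial graphs

Let $M\in\mathcal C$ have highest slope $0$, and let $w$ be a frame. Let $n$ be the rank of $P=P(M)$. The module $\det P$ is a twist of a unit-root object, so it is free. Choose a generator $\omega$. We do not yet assume (4).

Let $S$ be the affine space of $d$-tuples of polynomials $c(t)=c_0+c_1t+\dots+c_nt^n$. Define
$$\gamma:\mathbb G_m\times S\to X,\qquad(t,c)\mapsto(t,c(t)).$$
For a closed point $z\in S$, the corresponding curve extends to $\mathbb A^1_{k(z)}\to Y$. So the pullback $M_z$ is overconvergent at $t=0$. We apply §§3–4 to it with $d=0$, over the perfect field $k(z)$. The corresponding rings are written $K_z$, $R_z^\dagger$, and so on.

Put $\Lambda=W(k[c]^{\rm perf})[1/p]$. Each $z$ gives a contractive specialization $\Lambda\to K_z$. Scaling and reducing modulo $p$ shows:
$$\text{if }0\ne h\in\Lambda,\text{ then }|h(z)|=|h|\text{ for all }z\text{ in a dense open subset of }S.\tag{5}$$

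Let $P_S$ be the pullback of $P$ along $R\to\Lambda\langle t^{\pm1}\rangle$, $y\mapsto\sum_l[c_l]t^l$. It has a convergent $\Lambda$-linear connection. Functoriality of Witt vectors gives a second map $\tilde R\to\Lambda\langle t^{\pm1/p^\infty}\rangle$, with $y\mapsto[c(t)]$.

The two maps agree modulo $p$ on the coordinates. Transport therefore turns the pullback of $w$ into a row $w_S$ in $P_S\otimes\Lambda\langle t^{\pm1/p^\infty}\rangle$. Its specialization $w_z$ is a frame of $M_z$. We may use the same $D$, because the powers of $[c(t)]$ have no poles in $t$.

The substitution
$$y\mapsto c(t),\qquad\eta_j\mapsto c(t(1+\epsilon_j))-c(t)$$
induces a map on Witt vectors. By (2), it extends to a map $\gamma^*$ from $B_s$ to series in $t,\epsilon$ with coefficients in $\Lambda$, contractive for $|\cdot|_{0,s}$. This map commutes with the $\pi_j$.

Let $\Delta_z$ be the determinant series of the pullback $(P_z,\omega_z,w_z)$. By transitivity of transport, the specialization of $\gamma^*\Delta$ at $z$ is a unit times $\Delta_z$. If $\omega$ is horizontal, it equals $\Delta_z$.

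Now put $c_l'=c_lt^l$. This change of variables is a bijection on monomials. For $F=\sum_a t^aF_a(y,\xi)$ we have $\gamma^*F=\sum_a t^a\rho(F_a)$, where $\rho$ is induced by
$$y\mapsto c'(1),\qquad\eta_j\mapsto c'(1+\epsilon_j)-c'(1),\qquad\text{with } c'(\tau)=\textstyle\sum_l c_l'\tau^l.$$
Let $\operatorname{ord}'$ be the least total degree in $c_1',\dots,c_n',\epsilon$. Let $|\cdot|_s'$ be the Gauss norm giving these variables size $p^{-s}$ and giving $c'_0$ size $1$.

**Lemma 5.1.** *For $F\in B_s$ of $t$-degree zero,*
$$|F|_{0,(n+1)s}\le|\rho F|'_s\le|F|_{0,s}.$$
*In particular, $\gamma^*$ is injective.*

*Proof.* By (2) and continuity, it suffices to show that
$$\operatorname{ord}h\le\operatorname{ord}'\rho(h)\le(n+1)\operatorname{ord}h\qquad\text{for }h\in k[y,\epsilon,\eta].$$
The first inequality is clear.

For the second, put $\tau_j=1+\epsilon_j$ for $0\le j\le n$. Lagrange interpolation inverts $\rho$ on fraction fields:
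$$c'(\tau)=y+\sum_{j=1}^n\eta_j\prod_{0\le i\le n,\ i\ne j}\frac{\tau-\tau_i}{\tau_j-\tau_i}.$$
Let $v$ be the monomial valuation with $v(y)=0$, $v(\epsilon_j)=1$ and $v(\eta_j)=n+1$. Each denominator has valuation $n$. Thus $v(c_0')\ge0$, and $v(c_l')\ge1$ for $l\ge1$. Hence $\operatorname{ord}'\rho(h)\le v(h)\le(n+1)\operatorname{ord}h$. ∎

**Corollary 5.2.** *For closed points $z$ in a dense open subset $S^\circ\subset S$, we have $P_z=P(M_z)$, and this object is overconvergent.*

*Proof.* By Lemmas 3.3, 4.1 and 5.1, $\gamma^*\Delta\ne0$. By (5), $\Delta_z\ne0$ on a dense open subset. For these $z$, Lemmas 4.1 and 3.3 give $P_z=P(M_z)$. Apply Lemma 3.4. ∎

**Lemma 5.3.** *In proving Theorem 3.1, we may assume (4).*

*Proof.* Let $L$ be $\det P$ with its Frobenius rescaled by a power of $p$ so that it is unit-root. Let $\chi:\pi_1(X)\to\mathbb Z_p^\times$ be its character, and put $q=p(p-1)$. Then $\chi^q$ takes values in a group isomorphic to $\mathbb Z_p$. By Corollary 5.2 and (F4), it is unramified at $t=0$ on the curve of every $z\in S^\circ$.

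By Artin–Schreier–Witt theory, $\gamma^*\chi^q$ is given by an element $\ell=\sum_a\ell_at^a$ of $W(k[c,t^{\pm1}]^{\rm perf})$, taken modulo the image of $\varphi-1$. For $a<0$, the sum
$$\lambda_a=\sum_{j\in\mathbb Z}\varphi^{-j}(\ell_{p^ja})\in\Lambda$$
depends only on the class of $\ell$. Its formation commutes with specialization. At $z\in S^\circ$ the class has a representative without poles, so $\lambda_a(z)=0$. By (5), $\lambda_a=0$.

For $a<0$ put
$$f_a=\sum_{j\ge1}\varphi^{-j}(\ell_{p^ja})=-\sum_{j\le0}\varphi^{-j}(\ell_{p^ja}).$$
The two expressions show that only finitely many $f_a$ are nonzero modulo any power of $p$. The polar part of $\ell$ equals $(\varphi-1)\sum_{a<0}f_at^a$. So $\gamma^*\chi^q$ extends to $\mathbb A^1\times S$.

Setting $c_1=\dots=c_n=0$ shows that $\chi^q$ extends to $Y$. Thus $L^{\otimes q}$ is overconvergent.

Now $M'=M^{\oplus q}\oplus L^{\otimes-q}$ lies in $\mathcal C$, and $P(M')=P^{\oplus q}\oplus L^{\otimes-q}$. Its determinant has a generator satisfying (4). If $P(M')$ is overconvergent, so is its summand $P$. ∎

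We replace $M$ by $M'$ and redefine $w,n,S,S^\circ,\Delta$ accordingly. From now on (4) holds.

## 6. The uniform bound

**Proposition 6.1.** *After shrinking $S^\circ$, there is a $\beta_0$ such that $\Delta_z$ is supported in the cone $\beta_0$ for every closed point $z\in S^\circ$.*

*Proof.* **Step 1: convergence of Taylor series gives a cone.** For $r>0$, let $F_r$ be the completion of $K_z(t)$ for $|\cdot|_r$. Let $V$ be a differential module over $F_r$, normed by a basis. Let $G_m$ be the matrix of $\nabla^{[m]}$ on that basis.

The operators $t^m\partial_t^m/m!$ have norm at most $1$ on $F_r$. The Leibniz rule therefore gives
$$|G_m|_r\le\|\nabla^{[m]}\|\le\max_{i\le m}|G_i|_r .\tag{6}$$
The sequence $\|m!\,\nabla^{[m]}\|$ is submultiplicative. Hence
$$\sigma(V)=\lim_m\tfrac1m\log_p\|\nabla^{[m]}\|$$
exists, and it is independent of the basis. (The number $p^{-\sigma(V)}$ is the intrinsic radius of [K5].) If $m_0$ is a power of $p$, then $v_p(m_0!)=(m_0-1)/(p-1)$, and submultiplicativity gives
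$$\sigma(V)\le\frac1{m_0}\Big(1+\log_p\max_{i\le m_0}|G_i|_r\Big).\tag{7}$$

Fix $z\in S^\circ$ and a basis $\mathbf e$ of $P_z^\dagger$. By Lemma 3.4, $w_z=\mathbf ef$ for a matrix $f$ over $\tilde R_z^\dagger$. By (F1) and (4), $\omega_z$ generates $\det P_z^\dagger$.

Take $r>0$ so small that $f$, $\det(\mathbf e)$ and the connection matrix have finite norm $|\cdot|_{2r}$. Put $\sigma_z(r)=\sigma(P_z^\dagger\otimes F_r)$. The transport of $\pi_j^*w_z$ is
$$\mathbf e\sum_m u_j^m\,G_m\,\pi_j(f).$$
If $\max(0,\sigma_z(r))<s\le1$, the terms of this sum are bounded for $|\cdot|_{r,s}$. So $|\Delta_z|_{r,s}<\infty$. By Lemma 4.3, for all sufficiently small $r$,
$$\max(0,\sigma_z(r))<s\le1\ \Longrightarrow\ \Delta_z\text{ is supported in the cone }s/r.\tag{8}$$

Since $P_z^\dagger$ is an overconvergent isocrystal, $\sigma_z(r)<1$ for small $r$. So there is a least $\beta_z\ge1$ such that $\Delta_z$ is supported in the cone $\beta_z$.

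**Step 2: data independent of $z$.** Expand the entries of $w_S$ in the powers $t^\alpha$, for $\alpha\in\mathbb Z[1/p]\cap[0,1)$. Apply the operators $\nabla^{[j]}$ to the coefficients. This gives a subset $\Sigma_S\subset P_S$ that specializes to the set $\Sigma_z$ attached to $w_z$.

By Corollary 5.2, we can choose $v_1,\dots,v_n\in\Sigma_S$ with $\delta=\det(v_1,\dots,v_n)\ne0$. Define matrices $H_m$ over $\Lambda\langle t^{\pm1}\rangle$ by
$$(H_m)_{ij}=\det(v_1,\dots,v_{i-1},\nabla^{[m]}v_j,v_{i+1},\dots,v_n).$$
Then $\delta\,\nabla^{[m]}v=vH_m$. The norms $|H_m|_0$ grow subexponentially in $m$.

Apply (5) to one nonzero coefficient of $\delta$. After shrinking $S^\circ$, we obtain $\kappa>0$ with
$$|\delta_z|_r\ge\kappa\qquad(z\in S^\circ,\ 0\le r\le1).$$

**Step 3: a bound at radius $r_1=1/(2\beta_z)$.** Every monomial of $\Delta_z$ satisfies $-r_1a\le nD+|e|/2$. Therefore
$$|\Delta_z|_{r_1,1}\le p^{nD}|\Delta_z|_{0,1/2}\le p^{nD}|\Delta|_{0,1/2}.$$
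Since $\nabla^{[m]}=\binom{t\nabla_t}{m}$, the product $\nabla^{[m]}\nabla^{[j]}$ is an integer combination of the $\nabla^{[i]}$ with $i\le m+j$. Lemma 4.1 now gives
$$|H_{m,z}|_{r_1}\le C_1p^m,\tag{9}$$
with $C_1$ independent of $z$ and $m$.

**Step 4: a better bound at radius $r_2=r_1/2$.** By subexponential growth, we can choose a power $m_0$ of $p$ such that $h=\max_{m\le m_0}|H_m|_0$ satisfies
$$\frac1{m_0}\big(1+\log_p(ph/\kappa)\big)\le\frac18 .$$
Next choose $\beta_0\ge\max(2,n)$ with the following property: for $m\le m_0$ and $a<-\beta_0$, the coefficient of $t^a$ in $H_m$ has norm at most $h^2/(C_1p^{m_0})$. These choices do not depend on $z$.

Suppose that $\beta_z>\beta_0$. Let $m\le m_0$, and let $b_at^a$ be a term of $H_{m,z}$. If $a<-\beta_0$, then (9) gives
$$|b_a|p^{-r_2a}=\big(|b_a|\cdot|b_a|p^{-r_1a}\big)^{1/2}\le h .$$
If $a\ge-\beta_0$, then $|b_a|p^{-r_2a}\le h\,p^{\beta_0/(4\beta_z)}\le ph$. Hence
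$$|H_{m,z}|_{r_2}\le ph\qquad(m\le m_0).\tag{10}$$

**Step 5: contradiction.** For $0<r\le r_2$, the series $\delta_z$ and $H_{m,z}$ converge in $F_r$, by (9). Let $V_r$ be the differential module over $F_r$ on which $t\nabla_t$ has matrix $H_{1,z}/\delta_z$.

The matrices $H_{m,z}/\delta_z$ satisfy the recursion
$$(m+1)G_{m+1}=t\partial_tG_m+(G_1-m)G_m .$$
So they are the matrices of $\nabla^{[m]}$ on $V_r$. By (7) and (10), $\sigma(V_{r_2})\le1/8$.

By (6), $\limsup_m\frac1m\log_p|H_{m,z}|_{r_2}\le1/8$. At $r=0$ the corresponding limit superior is at most $0$. Log-convexity in $r$, followed by (6), gives
$$\sigma(V_r)\le\frac r{8r_2}=\frac{\beta_zr}2\qquad(0<r\le r_2).$$

The vectors $v_{j,z}$ lie in $P_z^\dagger$. So for small $r$ we have $V_r\cong P_z^\dagger\otimes F_r$. Apply (8) with $s=2\beta_zr/3$. It shows that $\Delta_z$ is supported in the cone $2\beta_z/3$. As $1<2\beta_z/3<\beta_z$, this contradicts the minimality of $\beta_z$. Hence $\beta_z\le\beta_0$. ∎

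*Proof of Theorem 3.1.* By Proposition 6.1, every coefficient of $\gamma^*\Delta$ outside the cone $\beta_0$ vanishes at all closed points of $S^\circ$. By (5) it is zero. So $\gamma^*\Delta$ is supported in the cone $\beta_0$.

Write $\Delta=\sum_a t^a\Delta_a$. A monomial $c'^{\,b}\epsilon^e$ of $\rho(\Delta_a)$ gives the monomial $t^{a+\sum_l l|b_l|}c^b\epsilon^e$ of $\gamma^*\Delta$. Hence
$$a+\sum_l l|b_l|+\beta_0|e|\ge-nD .$$
Since $\beta_0\ge n$, every monomial of $\rho(\Delta_a)$ has $\operatorname{ord}'$ at least $-(a+nD)/\beta_0$.

Put $s=1/(n+1)$ and $r=s/(2\beta_0)$. Lemma 5.1 gives
$$|\Delta_a|_{0,1}\le|\rho\Delta_a|'_s\le p^{r(a+nD)}\,|\rho\Delta_a|'_{s/2}\le p^{r(a+nD)}\,|\Delta|_{0,s/2}.$$
Thus $|\Delta|_{r,1}<\infty$. By Proposition 4.2, $P$ is overconvergent. ∎

## 7. Extensions

An extension of overconvergent objects need not be overconvergent. We first treat a case where it automatically is.

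**Lemma 7.1.** *Let $0\to E\to M\to\mathcal O\to0$ be exact in $F\text{-Isoc}(X)$. Let $E_0\subset E$ have constant Newton polygon and positive slopes. If $E_0$, $E$ and $M/E_0$ are overconvergent, then so is $M$.*

*Proof.* By (F5) and Lemma 2.1, we may pass to an alteration on which $E_0$, $E$, $E/E_0$ and $M/E_0$ have log extensions. Denote these by bars. The exact sequences relating the four objects extend.

Work on an affine open subset of the alteration, with a smooth formal lift and étale coordinates adapted to the boundary. Use the Frobenius lift that raises the coordinates to the $p$-th power. Let $A\subset A'$ be the affinoid algebras of this open subset and of the complement of its boundary. Let $\Omega$ be the module of log one-forms over $A$. The inclusion $A\subset A'$ is isometric. By (F6), $\varphi-1$ is therefore bijective on each of $E_0$, $E_0\otimes_A\Omega$ and $\bar E_0\otimes_A\Omega$.

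Choose $\bar m\in\overline{M/E_0}$ lifting $1$. Lift $(\varphi-1)\bar m$ to $a\in\bar E$, and lift $\nabla\bar m$ to $b\in\bar E\otimes\Omega$. Lift $\bar m$ to $m\in M$. After changing $m$ by an element of $E_0$, we may assume that $(\varphi-1)m=a$.

Then $\nabla m-b\in E_0\otimes\Omega$, and
$$(\varphi-1)(\nabla m-b)=\nabla a-(\varphi-1)b\in\bar E_0\otimes\Omega .$$
By bijectivity of $\varphi-1$, we get $\nabla m-b\in\bar E_0\otimes\Omega$. So $\bar E\oplus Am$ is a module with log connection and Frobenius structure extending $M$. Hence $M$ is overconvergent. ∎

**Lemma 7.2.** *Let $0\to E\to M\to\mathcal O\to0$ be exact, with $M\in\mathcal C$ and $E$ overconvergent. Then $M$ is overconvergent.*

*Proof.* Let $j$ be the number of positive slopes of $E$, counted with multiplicity. Let $\lambda$ be their sum. The object $T=\bigwedge^{j+1}M$ lies in $\mathcal C$ and has highest slope $\lambda$. There is an exact sequence
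$$0\to\textstyle\bigwedge^{j+1}E\to T\to\bigwedge^jE\to0 .$$

By Theorem 3.1, $P(T)$ is overconvergent. By (F1), so are the kernel and the image $Q$ of $P(T)\to\bigwedge^jE$. The preimage of $Q$ in $T$ is
$$T'=P(T)+\textstyle\bigwedge^{j+1}E .$$
This is the pushout of $P(T)$ and $\bigwedge^{j+1}E$ along that kernel, so it is overconvergent.

The wedge product $M\otimes Q\to T$ lands in $T'$. It therefore defines a morphism
$$\psi:M\to V=Q^\vee\otimes T'$$
with overconvergent target. Put $E_0=\ker\psi$.

At a closed point, decompose the fibre of $M$ by slopes. The quotient $(\bigwedge^jE)/Q$ has slopes less than $\lambda$. So the fibre of $Q$ contains the line $\bigwedge^jE_{>0}$. A vector whose wedge product with this line vanishes lies in $E_{>0}$. Hence $E_0\subset E$, and $E_0$ has positive slopes.

Now $E_0=\ker(E\to V)$ is overconvergent by (F1). The object $M/E_0\cong\psi(M)$ is the preimage in $V$ of the image of the induced map $\mathcal O\to V/\psi(E)$. So it is overconvergent by (F1) as well. Lemma 7.1 applies. ∎

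*Proof of Theorem 1.1.* By Lemma 2.2, it suffices to show that every nonzero $M\in\mathcal C$ is overconvergent. We use induction on the rank.

By Theorem 3.1, the nonzero subobject $P=P(M)$ is overconvergent. The quotient $Q=M/P$ lies in $\mathcal C$ and has smaller rank, so it is overconvergent. We may assume $Q\ne0$.

Let $M_1\subset M\otimes Q^\vee$ be the preimage of $\mathcal O\cdot\mathrm{id}\subset Q\otimes Q^\vee$. It lies in $\mathcal C$, and it is an extension of $\mathcal O$ by $P\otimes Q^\vee$. By Lemma 7.2, it is overconvergent.

Finally, $M$ is the pushout of $M_1\otimes Q$ along the evaluation map $P\otimes Q^\vee\otimes Q\to P$. By (F1), $M$ is overconvergent. ∎

## References

[CT] B. Chiarellotto and N. Tsuzuki, *Log-growth filtration and Frobenius slope filtration of $F$-isocrystals at the generic and special points*, Doc. Math. 16 (2011).

[dJ1] A. J. de Jong, *Smoothness, semi-stability and alterations*, Publ. Math. IHÉS 83 (1996).

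[dJ2] A. J. de Jong, *Homomorphisms of Barsotti–Tate groups and crystals in positive characteristic*, Invent. Math. 134 (1998).

[GKU] T. Grubb, K. S. Kedlaya and J. Upton, *A cut-by-curves criterion for overconvergence of $F$-isocrystals*, arXiv:2202.03604.

[K1] K. S. Kedlaya, *Notes on isocrystals*, J. Number Theory 237 (2022), arXiv:1606.01321.

[K2] K. S. Kedlaya, *More étale covers of affine spaces in positive characteristic*, J. Algebraic Geom. 14 (2005).

[K3] K. S. Kedlaya, *Semistable reduction for overconvergent $F$-isocrystals, I*, Compos. Math. 143 (2007).

[K4] K. S. Kedlaya, *Semistable reduction for overconvergent $F$-isocrystals, IV*, Compos. Math. 147 (2011).

[K5] K. S. Kedlaya, *$p$-adic Differential Equations*, Cambridge University Press, 2010.

[KL] K. S. Kedlaya and R. Liu, *Relative $p$-adic Hodge theory: foundations*, Astérisque 371 (2015).

[KM] J. Kramer-Miller, *Log-decay $F$-isocrystals on higher dimensional varieties*, arXiv:1902.04730.

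[RG] M. Raynaud and L. Gruson, *Critères de platitude et de projectivité*, Invent. Math. 13 (1971).

[S1] A. Shiho, *Cut-by-curves criterion for the overconvergence of $p$-adic differential equations*, arXiv:0906.4383.

[S2] A. Shiho, *Cut-by-curves criterion for the log extendability of overconvergent isocrystals*, arXiv:0906.4381.

[Sw] R. G. Swan, *Projective modules over Laurent polynomial rings*, Trans. Amer. Math. Soc. 237 (1978).

[T] N. Tsuzuki, *Minimal slope conjecture of $F$-isocrystals*, Invent. Math. 231 (2023), arXiv:1910.03871.
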